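# Schmidt games and nondense orbits without conformality: a sharp smoothness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tseng proved that, for a $C^2$ expanding map of the circle, the points whose orbits stay away from a given point form a winning set for Schmidt's game. He asked whether this holds in higher dimensions and for Anosov diffeomorphisms. We answer both questions. For every $C^\infty$ expanding map, Anosov diffeomorphism or partially hyperbolic diffeomorphism, the set is hyperplane absolute winning. It suffices that the map be $C^r$ with $r>\kappa$, where $\kappa$ is the ratio of the largest to the smallest unstable expansion exponent. This threshold is sharp. In particular, for every finite $r$ there are $C^r$ expanding maps of $\mathbb T^2$ and $C^r$ Anosov diffeomorphisms of $\mathbb T^4$ for which the set is not winning.

## 1. Introduction

For a self-map $f$ of a closed Riemannian manifold $M$ and a point $y\in M$, put
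$$E(f,y)=\Big\{x\in M:\ \inf_{n\ge0}d(f^nx,y)>0\Big\}.$$

### The games

In Schmidt's $(\alpha,\beta)$-game [S], Bob and Alice alternately choose nested closed balls. Alice multiplies the radius by $\alpha$ and Bob multiplies it by $\beta$. A set is *$\alpha$-winning* if, for every $\beta\in(0,1)$, Alice can force the point of intersection into it. It is *winning* if it is $\alpha$-winning for some $\alpha\in(0,1)$.

The *hyperplane game* [BFKRW] is played in $\mathbb R^d$ with a parameter $\beta\in(0,1/3)$. When Bob has chosen a ball of radius $\rho$, Alice deletes a neighbourhood of a hyperplane, of radius at most $\beta\rho$. Bob then chooses a ball of radius at least $\beta\rho$ in what remains. A set is *hyperplane absolute winning* (HAW) if, for every $\beta$, Alice can force the intersection of the balls to meet it.

HAW sets are $\alpha$-winning for all $\alpha<1/2$ and have full Hausdorff dimension in every open set. The class is closed under countable intersections and $C^1$ diffeomorphisms. It is defined on manifolds through charts [BFKRW, KW].

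### Previous results

Urbański [U] proved that nondense orbits have full dimension for $C^2$ expanding maps and transitive Anosov diffeomorphisms. Tseng [T1] proved that $E(f,y)$ is winning for $C^2$ expanding circle maps, and ended his paper with the two questions above. To my knowledge, the best results since then need either algebraic structure or conformality.

* **Algebraic maps.** Following Dani [Da], the winning and HAW properties were proved for toral endomorphisms [BFK, BFKRW, BFS] and for affine maps of homogeneous spaces [AGK]. Tseng [T2] treated Anosov diffeomorphisms of $\mathbb T^2$ that are $C^1$-conjugate to linear ones.
* **Conformal maps.** Wu [W1, W3] proved winning for maps that are conformal on unstable manifolds, and the stronger absolute winning property for conformal expanding maps. Recent work covers intermittent interval maps [Du] and classes of rational maps [J].
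* **General maps.** Wu [W2, W3] proved winning for a modified game built from $f$ itself. This gives full dimension, but does not allow one to intersect sets coming from different maps.

The general problem is called "widely open" in [W3]. The obstacle, described in [T2, §3.1], is that iterates of a nonconformal map distort small balls in an uncontrolled way.

### New results

Write $m(A)=\min_{|v|=1}|Av|$. Call a local diffeomorphism $f:M\to M$ *partially expanding* if there is a continuous invariant splitting $TM=E^{cs}\oplus E^u$, with $E^u\neq0$, such that for some $n\geq 1$ and all $x$,
$$m(Df^n|E^u_x)>\max\{1,\|Df^n|E^{cs}_x\|\}.$$
This includes expanding maps ($E^{cs}=0$), Anosov diffeomorphisms ($E^{cs}=E^s$) and partially hyperbolic diffeomorphisms. Define
$$\kappa(f)=\inf_n\ \max_{x\in M}\ \frac{\log\|Df^n|E^u_x\|}{\log m(Df^n|E^u_x)}\in[1,\infty),$$
where the infimum is over those $n$ for which the denominator is everywhere positive. For noninteger $r$, $C^r$ denotes the usual Hölder class.

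**Theorem A.** *Let $f$ be a partially expanding $C^r$ map with $r>\kappa(f)$. Let $\Sigma\subset M$ be a $C^r$ immersed submanifold with $T_x\Sigma\not\subset E^{cs}_x$ for all $x\in\Sigma$, for example $M$ itself or an unstable leaf. Then the following sets are HAW in $\Sigma$:*

1. *$\{x\in\Sigma:\inf_{n\ge 0} d(f^nx,y_n)>0\}$, for any sequence $(y_n)$ in $M$;*
2. *the set of $x\in \Sigma$ whose orbit has no limit point in $Z$, for any smooth embedded submanifold $Z$ with $T_zZ\cap E^u_z=0$ for all $z\in Z$.*

*In particular, $E(f,y)$ is HAW for every partially expanding $C^\infty$ map and every $y$.*

**Theorem B.** *Let $1<r<\kappa_0<\infty$. There exist a $C^r$ expanding map $f$ of $\mathbb T^2$, and a volume-preserving $C^r$ Anosov diffeomorphism $f$ of $\mathbb T^4$, such that $\kappa(f)<\kappa_0$, $f(0)=0$, and $E(f,0)$ is not $\alpha$-winning for any $\alpha$.*

So the hypothesis $\kappa(f)<r$ cannot be weakened to $\kappa(f)<r+\varepsilon$, for any $r>1$ and $\varepsilon>0$. Tseng's questions have a negative answer in his $C^2$ setting and a positive answer for $C^\infty$ maps.

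Theorem A immediately gives the intersection property that motivated the questions.

**Corollary C.** *Let $f_1,f_2,\dots$ be $C^\infty$ expanding maps, Anosov diffeomorphisms or partially hyperbolic diffeomorphisms of $M$, and let $Y\subset M$ be countable. Then $\bigcap_i\bigcap_{y\in Y}E(f_i,y)$ is HAW, and so has full dimension in every open set.*

The same holds for $C^{1+\theta}$ maps that are conformal on $E^u$, since these have $\kappa=1$. This settles the question about countable families left open in [W3, §3].

**Corollary D.** *Let $Q$ be a closed smooth manifold of negative sectional curvature, let $p\in Q$, and let $Y\subset Q$ be countable. The directions at $p$ whose geodesic ray has no limit point in $Y$ form a HAW subset of the unit sphere $S_pQ$.*

For locally symmetric spaces, compare [AGK, Theorem B1].

Two cases are not decided here: the borderline $r=\kappa(f)$, and whether the larger set $\bigcup_yE(f,y)$ can fail to be winning below the threshold.

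### The ideas

For Theorem A, we approximate rescaled iterates by polynomials of bounded degree, an idea that goes back to Yomdin [Y]. The approximation can fail where cancellation makes $\|Df^n\|$ abnormally small. Alice therefore avoids those places as well as the target. The distortion estimate is proved along the play, by the same induction that defines her strategy.

For Theorem B, we perturb a product map. The perturbation translates one coordinate by a function of the other that has many plateaus. A $C^r$ function can have a plateau of width $\rho$ and height almost $\rho^r$. If the translated coordinate then expands with an exponent more than $r$ times as large, Bob's choice of plateau overwrites earlier moves of Alice.

## 2. Avoiding many polynomials

In Sections 2–4 we play the hyperplane game with a fixed $\beta$. By deleting a hyperplane through the centre, Alice forces the radius to be at least halved. So for any $\rho_0$ not exceeding the current radius, she can *shrink* Bob's ball to a radius in $[\beta\rho_0,\rho_0]$.

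The next lemma is a form of the "percentage" argument of [BFK, BFS].

**Lemma 2.1.** *There is $A_0=A_0(\beta,d)$ with the following property. Given Bob's ball of radius $R$ and at most $N$ hyperplanes, where $N\ge2$, Alice can force in finitely many moves a ball of radius at least $N^{-A_0}R$ at distance at least $N^{-A_0}R$ from all of them.*

*Proof.* Let $B(z,\rho)$ be the current ball. Write each remaining hyperplane as $\langle\nu,x-z\rangle=\rho t$ with $|\nu|=1$. Those with $|t|>2$ are at distance at least $\rho$ from the ball and can be discarded.

Partition $S^{d-1}\times[-2,2]$ into $K=K(\beta,d)$ classes, within each of which $|\nu-\nu'|+|t-t'|\le\beta/2$. Alice deletes the $\beta\rho$-neighbourhood of one hyperplane from the most populous class. Bob's next ball is at distance at least $\beta\rho/2$ from every hyperplane in that class.

Each move thus disposes of a proportion at least $1/K$ of the hyperplanes, and $O(\log N)$ moves suffice. Each move multiplies the radius by at least $\beta$. ∎

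Fix an integer $q\ge1$. For a polynomial map $P$ of degree at most $q$ and a ball $B=B(z,R)$, put
$$\|P\|_B=\max_{0\le j\le q}R^j\|D^jP(z)\|.$$
It is known that Alice can avoid a single algebraic hypersurface [FKMS]. We need polynomial dependence on the number of hypersurfaces.

**Lemma 2.2.** *There is $A\ge1$, depending only on $\beta$, $q$ and the dimensions, with the following property. Given Bob's ball $B$ of radius $R$ and at most $N$ polynomial maps $P_i$ of degree at most $q$, where $N\ge2$, Alice can force in finitely many moves a ball of radius in $[N^{-A}R,R/2]$ on which*
$$|P_i|\ge N^{-A}\|P_i\|_B\quad\text{for all }i.$$

*Proof.* Rescale so that $B$ is the unit ball. By passing to a largest coordinate and normalizing, we may assume that each $P_i$ is scalar with $\|P_i\|_B=1$. Put $M_{i,j}(x)=\max_{|a|\le j}|\partial^aP_i(x)|$. By equivalence of norms, $c\le M_{i,q}\le C$ on $B$.

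Suppose that $j\ge1$, that the current ball has radius at least $\epsilon$, and that $M_{i,j}\ge\epsilon$ on it for all $i$. Alice shrinks it to $B(z,\rho)$ with $\rho\in[\beta\rho_0,\rho_0]$. Here $\rho_0=c_1\epsilon N^{-A_0}$, and $c_1\le 1/2$ is a small constant.

If $M_{i,j-1}(z)\ge\epsilon$, then $M_{i,j-1}\ge\epsilon/2$ on this ball. Otherwise some derivative $Q_i$ of $P_i$ of order $j-1$ has $|\nabla Q_i(z)|\ge\epsilon$. Alice applies Lemma 2.1 to the hyperplanes
$$Q_i(z)+\nabla Q_i(z)\cdot(x-z)=0.$$
On the resulting ball,
$$|Q_i|\ge\epsilon N^{-A_0}\rho-C\rho^2\ge\tfrac12\epsilon N^{-A_0}\rho.$$
So our supposition now holds with $j-1$ in place of $j$ and $c\epsilon^2N^{-2A_0}$ in place of $\epsilon$. After $q$ repetitions we reach $j=0$. Constants can be absorbed into powers of $N$, because $N\ge2$. ∎

## 3. Alice's strategy

Write $r=q+\theta$, with $q\ge1$ an integer and $0<\theta\le1$. Let $B^*\subset\mathbb R^d$ be Bob's first ball. Consider maps
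$$g_0:B^*\to\mathbb R^p,\qquad F_n:\mathbb R^p\to\mathbb R^p,\qquad\psi_n:\mathbb R^p\to\mathbb R^{p'}\qquad(n\ge0),$$
whose derivatives of orders $1,\dots,q$ are bounded and $\theta$-Hölder, uniformly in $n$. Put
$$g_{n+1}=F_n\circ g_n,\qquad u_n=\psi_n\circ g_n,\qquad J_n(x)=\|Dg_n(x)\|.$$

**Proposition 3.1.** *Suppose there are $c,C>0$, $\lambda>1$ and $0<\kappa<r$ such that, on $B^*$ and for all $0\le k\le n$,*

* **(H1)** $J_0\ge c$ *and* $J_n\ge c\lambda^{n-k}J_k$;
* **(H2)** $\|DF_{n-1}(g_{n-1}x)\cdots DF_k(g_kx)\|\le C\,(J_n(x)/J_k(x))^\kappa$;
* **(H3)** $|u_n|+\|Du_n\|/J_n\ge c$.

*Then Alice can force the balls to shrink to a point $x$ with $\inf_n|u_n(x)|>0$.*

*Proof.* Choose a large integer $N$ and put $\eta=N^{-A}$, with $A$ from Lemma 2.2. Then choose $\delta\in(0,1)$ so small that
$$\eta^{-3r}\delta^\theta\le\eta^5.\tag{3.1}$$
Below, $c$ and $C$ denote positive constants that may depend on the data and on $\beta$, but not on $N$, $\delta$ or the stage of the game.

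For a ball $B\subset B^*$ of radius $R$, put
$$a_n(B)=\max_{1\le j\le q}R^j\sup_B\|D^jg_n\|.$$
This quantity does not increase when $B$ is replaced by a smaller ball inside it. It tends to infinity with $n$, by (H1). By the chain rule, $a_n(B)\le1$ implies $a_{n+1}(B)\le Ca_n(B)$.

Alice first shrinks to a ball $B_0$ with radius $R_0\in[c\delta,C\delta]$ and $a_0(B_0)\le\delta$. She then plays in stages. Stage $s$ starts with a ball $B_s$ of radius $R_s$.

Let $n_s$ be the largest integer such that $a_k(B_s)\le\delta$ for all $k\le n_s$, and put $n_{-1}=0$. The sequence $(n_s)$ is nondecreasing, and
$$a_{n_s}(B_s)\ge c\delta.\tag{3.2}$$
Alice maintains the invariant
$$R_sJ_{n_{s-1}}\ge\eta^3\delta\quad\text{on }B_s.\tag{$I_s$}$$
If $N$ is large, $(I_0)$ holds. Assume $(I_0),\dots,(I_s)$.

**Step 1: few times belong to one stage.** By (H1), for $t\le s$ and $k\ge n_{t-1}$,
$$R_tJ_k\ge c\lambda^{k-n_{t-1}}\eta^3\delta\quad\text{on }B_t.\tag{3.3}$$
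Since $R_sJ_{n_s}\le\delta$, it follows for large $N$ that
$$n_s-n_{s-1}\le C\log(1/\eta)=CA\log N\le N-2.\tag{3.4}$$

**Step 2: the iterates are almost polynomial.** We claim that for $n\le n_s$ and $x,x'\in B_s$,
$$R_s^q\|D^qg_n(x)-D^qg_n(x')\|\le C\eta^5\delta,\tag{3.5}$$
and that the same bound holds for $u_n$.

For $k\le n$, let $t\ge0$ be the first stage with $k\le n_t$, and put $\rho_k=R_t\ge R_s$. On $B_s$ we have
$$\|D^jg_k\|\le\delta\rho_k^{-j}\qquad(1\le j\le q).\tag{3.6}$$
Also $\rho_kJ_k(x)\ge c\eta^3\delta$ by (3.3), while $R_sJ_n(x)\le\delta$. Hence
$$R_s/\rho_k\le C\eta^{-3}J_k(x)/J_n(x).\tag{3.7}$$

Put $\Delta_k=D^qg_k(x)-D^qg_k(x')$. By the chain rule, $D^qg_{k+1}$ is $DF_k(g_k)D^qg_k$ plus boundedly many terms of the form
$$D^mF_k(g_k)\big(D^{j_1}g_k,\dots,D^{j_m}g_k\big),\qquad m\ge2,\quad j_i\ge 1,\quad j_1+\dots+j_m=q.$$
Between $x$ and $x'$, (3.6) shows that $D^jg_k$ varies by at most $2\delta\rho_k^{-j}R_s/\rho_k$ for $0\le j<q$. Consequently $D^mF_k(g_k)$ varies by at most $C(\delta R_s/\rho_k)^\theta$ for $1\le m\le q$. Therefore
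$$\Delta_{k+1}=DF_k(g_kx)\Delta_k+S_k,\qquad R_s^q\|S_k\|\le C\delta^{1+\theta}(R_s/\rho_k)^r.\tag{3.8}$$
Since $\rho_0=R_0\le C\delta$ and $r\ge1+\theta$, we also have
$$R_s^q\|\Delta_0\|\le CR_s^r\le C\delta^{1+\theta}(R_s/\rho_0)^r.$$

Iterate (3.8), and use (H1), (H2) and (3.7):
$$R_s^q\|\Delta_n\|\le C\delta^{1+\theta}\sum_{k=0}^n\Big(\frac{J_n(x)}{J_k(x)}\Big)^{\kappa}\Big(\frac{R_s}{\rho_k}\Big)^r\le C\eta^{-3r}\delta^{1+\theta}\sum_{k=0}^n\Big(\frac{J_k(x)}{J_n(x)}\Big)^{r-\kappa}.$$
The last sum is bounded, by (H1) and $r>\kappa$. Now (3.1) gives (3.5). One more application of (3.8), with $\psi_n$ in place of $F_n$, gives the bound for $u_n$.

**Step 3: the moves.** Let $Q_n$ be the Taylor polynomial of degree $q$ of $u_n$ at the centre of $B_s$, and let $P$ be that of $g_{n_s}$. By Step 2, on $B_s$ and for $n\le n_s$,
$$|u_n-Q_n|\le C\eta^5\delta,\qquad R_s^j\|D^j(g_{n_s}-P)\|\le C\eta^5\delta\quad(0\le j\le q).$$
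By (H3) and (3.3),
$$\|Q_n\|_{B_s}\ge c\eta^3\delta\qquad(n_{s-1}\le n\le n_s).$$
By (3.2), the matrix-valued polynomial $R_sDP$ satisfies $\|R_sDP\|_{B_s}\ge c\delta$ when $N$ is large.

Alice applies Lemma 2.2 to these $Q_n$ and to $R_sDP$. By (3.4) there are at most $N$ polynomials. She obtains a ball $B_{s+1}$ with $\eta R_s\le R_{s+1}\le R_s/2$. If $N$ is large, then on this ball
$$|u_n|\ge c\eta^4\delta-C\eta^5\delta\ge\eta^5\delta\qquad(n_{s-1}\le n\le n_s),$$
$$R_sJ_{n_s}\ge c\eta\delta-C\eta^5\delta\ge\eta^2\delta.$$
The second inequality gives $(I_{s+1})$, which completes the induction.

Since $R_s\to0$, we have $n_s\to\infty$. So the limit point satisfies $|u_n|\ge\eta^5\delta$ for every $n$. ∎

## 4. Proofs of Theorem A and Corollary D

*Proof of Theorem A.* Embed $M$ smoothly in some $\mathbb R^p$, and let $\Pi$ be the projection of a tubular neighbourhood onto $M$. Let $F_n=F$ be a compactly supported $C^r$ map equal to $f\circ\Pi$ near $M$. Let $g_0$ be a $C^r$ local parametrization of $\Sigma$, restricted to Bob's first ball. Then $g_n=f^n\circ g_0$.

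Fix $\kappa$ with $\kappa(f)<\kappa<r$, and write $m_n(z)=m(Df^n|E^u_z)$. Norms are submultiplicative and $m$ is supermultiplicative. Hence, for some $\lambda>1$,
$$m_n(z)\ge c\lambda^n,\qquad\|Df^n|E^{cs}_z\|\le C\lambda^{-n}m_n(z),\qquad\|Df^n(z)\|\le Cm_n(z)^\kappa.\tag{4.1}$$

Let $\pi^u$ be the projection onto $E^u$ along $E^{cs}$. By compactness and the hypothesis on $\Sigma$, we have $\|\pi^uDg_0\|\ge c$. So $\|\pi^uDg_n(x)\|\ge c\,m_n(g_0x)$. By (4.1), the $E^{cs}$-component of $Dg_n$ has norm at most $C\lambda^{-n}\|\pi^uDg_n\|$. Thus $J_n\asymp\|\pi^uDg_n\|$, and
$$J_n(x)/J_k(x)\ge c\,m_{n-k}(g_kx).$$
Together with (4.1), this gives (H1) and (H2).

For part 1, take $\psi_n(z)=z-y_n$. Then (H3) is immediate, and Proposition 3.1 applies.

For part 2, cover $Z$ by countably many small closed discs $Z_0\subset Z$. Each is the zero set of a smooth map $\psi:M\to\mathbb R^{p'}$ with $\ker D\psi(z)=T_zZ$ on $Z_0$. To construct $\psi$, extend local defining equations of $Z$, and append a nonnegative smooth function vanishing exactly on $Z_0$. Extend $\psi$ to $\mathbb R^p$ with compact support.

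Where $|\psi|$ is small on $M$, the restriction $D\psi|E^u$ is uniformly injective. The $E^{cs}$-component of $Dg_n$ is $O(\lambda^{-n}J_n)$, so (H3) holds with $\psi_n=\psi$ for all large $n$. For the remaining $n$, take $\psi_n$ to be a nonzero constant. By Proposition 3.1, the points whose orbits have no limit point in $Z_0$ form a HAW set. Now intersect over the discs. ∎

*Proof of Corollary D.* Let $\varphi_t$ be the geodesic flow on $M=SQ$, and let $\epsilon>0$ be less than the injectivity radius. The flow is Anosov, so $f=\varphi_\epsilon$ is partially expanding. For $y\in Y$, put
$$\Sigma=S_pQ,\qquad Z=\{\varphi_tv:v\in S_yQ,\ |t|<\epsilon\}.$$
Nonzero stable and unstable Jacobi fields never vanish. Hence $T\Sigma\cap E^{cs}=0$ and $TZ\cap E^u=0$. If the ray in direction $v$ has $y$ as a limit point, then the $f$-orbit of $v$ has a limit point in $Z$. Apply Theorem A(2) and intersect over $y\in Y$. ∎

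## 5. The maps of Theorem B

The notation of Sections 5 and 6 is independent of that in Sections 2–4.

### 5.1. One factor

Choose positive integers $u<v$ and real numbers $r_1,\kappa_1$ with
$$r<r_1<v/u<\kappa_1<\kappa_0.$$
Take $\lambda\ge101$ so large that $\Lambda=\lambda^{\kappa_1}$ satisfies
$$\Lambda>\lambda+2,\qquad v\log\lambda<u\log(\Lambda-1),\qquad\log(\Lambda+1)<\kappa_0\log(\lambda-1).$$
Choose $S$ and a compact interval $\mathcal I$ with
$$[S/v,S/u]\subset\operatorname{int}\mathcal I,\qquad\mathcal I\subset(\log\lambda,\log(\Lambda-1)).$$

We use five *letters* $0,1,\mathsf A,\mathsf B,\#$, placed at the points $0,\frac15,\frac25,\frac35,\frac45$ of $\mathbb T=\mathbb R/\mathbb Z$. For each letter $a$, let $W_a\subset V_a\subset U_a$ be the closed arcs about its point with radii $0.01$, $0.04$ and $0.05$. Let $\chi_a:\mathbb T\to[0,1]$ be smooth, supported in $U_a$, and equal to $1$ on $V_a$.

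Choose a smooth map $\gamma:\mathbb T\to\mathbb T$ with $\gamma(0)=0$ and $\lambda\le\gamma'\le\Lambda$, such that $\gamma'=\Lambda$ on $U_1$ and $\gamma'=\lambda$ on the other four arcs. This is possible because $\Lambda-\lambda>2$ lets us make $\int\gamma'$ an integer.

We treat two cases at once:

* $b=0$: $X=\mathbb T$ and $g=\gamma$;
* $b=1$: $X=\mathbb T^2$ and $g(x_1,x_2)=(\gamma(x_1)-x_2,\ x_1)$.

In the second case, $Dg$ strictly preserves the cone $|w_2|\le|w_1|$ and expands it, in the maximum norm, by factors in $[\lambda-1,\Lambda+1]$. The inverse does the same with the coordinates exchanged. So $g$ is Anosov.

Every sufficiently small $C^1$ perturbation of $g\times g$ is therefore expanding (if $b=0$) or Anosov (if $b=1$), and has $\kappa<\kappa_0$.

Let $\pi:X\to\mathbb T$ be the first coordinate, and let $e$ be the first basis vector. Given real numbers $h_0,h_1,\dots$, called *kicks*, put
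$$G_0=\mathrm{id},\qquad G_{i+1}=g\circ G_i+h_ie,\qquad J_n=\partial_1(\pi\circ G_n).$$
Write $J_n^0$ for $J_n$ when all kicks vanish. All estimates below are uniform in the kicks.

We have $J_{i+1}=\gamma'(\pi G_i)J_i-bJ_{i-1}$, with $J_0=1$ and $J_{-1}=0$. By induction,
$$\gamma'(\pi G_ix)-1\le J_{i+1}(x)/J_i(x)\le\gamma'(\pi G_ix).\tag{5.1}$$
Let $Q$ be any product of matrices $Dg(\cdot)$. When $b=1$, the same induction on columns and on rows gives $|Q_{12}|,|Q_{21}|\le Q_{11}/100$ and $|Q_{22}|\le Q_{11}$. So in both cases any two such products satisfy
$$Q_{11}\le\|Q\|\le2Q_{11},\qquad\tfrac12Q_{11}Q'_{11}\le(QQ')_{11}\le2Q_{11}Q'_{11}.\tag{5.2}$$

Next,
$$\|D^kG_n\|\le C_kJ_n^k\qquad(k\ge1).\tag{5.3}$$
For $k=1$ this is (5.2). For $k\ge2$, induction on $k$ gives $D^kG_{i+1}=Dg(G_i)D^kG_i+O(J_i^k)$. Hence $\|D^kG_n\|\le C\sum_{i<n}(J_n/J_i)J_i^k\le CJ_n^k$.

In particular, the functions $1/J_n$ are uniformly Lipschitz. So there is $\zeta\in(0,1)$ such that $|x'-x|\le\zeta/J_n(x)$ implies
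$$\tfrac12\le\frac{J_i(x')}{J_i(x)}\le2\quad\text{and}\quad|G_ix'-G_ix|\le10^{-3}\,2^{i-n}\qquad(i\le n).\tag{5.4}$$

The next lemma lets Bob choose an itinerary and an expansion rate together.

**Lemma 5.1 (writing).** *There are constants $n_*,\ell_*,\epsilon>0$ and $C_*\ge1$ with the following property. Let $x\in X$, $n\ge0$, $\ell\ge\ell_*$ and $s\in\mathcal I$, and suppose that $h_i=0$ for $i\ge n$. Prescribe letters at no more than $\epsilon\ell$ of the times in $[n+n_*,n+\ell]$. Then there is $x'=x+te$, with $|t|\le\zeta/J_n(x)$, such that:*

**(a)** *for $n+n_*\le i\le n+\ell$ we have $\pi G_ix'\in W_{a_i}$, where $a_i$ is the prescribed letter if there is one, and $a_i\in\{0,1\}$ otherwise;*

**(b)** $C_*^{-1}\le J_{n+\ell}(x')\big/\big(e^{s\ell}J_n(x)\big)\le C_*$;

**(c)** *if $a_{i-k}=\dots=a_{i+k}=0$, then $|\pi G_ix'|\le2^{-k}$.*

*Proof.* We first realize an arbitrary word $(a_i)$. For $|t|\le\zeta/J_n(x)$, the lifts of $\xi_i(t)=\pi G_i(x+te)$ to $\mathbb R$ are increasing, with derivative $J_i$. By (5.1) and (5.4), the range of $\xi_{n+n_*}$ has length at least $2$, for a suitable constant $n_*$.

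If $\xi_i$ maps a parameter interval onto a lift of $W_{a_i}$, then $\xi_{i+1}$ maps it onto an interval of length at least $100\cdot0.02=2$. That interval contains a lift of $W_{a_{i+1}}$. Nested parameter intervals now give (a).

When $a_{i-1}=a_i=a_{i+1}=0$, use representatives in $[-0.01,0.01]$. We can choose the next parameter interval so that $\xi_{i+1}=\lambda\xi_i-b\xi_{i-1}$ holds in $\mathbb R$, because the right side ranges over an interval containing $[-1,1]$. Then $|\xi_i|\le\frac12\max(|\xi_{i-1}|,|\xi_{i+1}|)$, which gives (c).

It remains to choose the unprescribed letters. By (5.2) and (5.4), $J_{n+\ell}(x')\asymp J_n(x)\mathcal J$, where $\mathcal J$ is the $(1,1)$ entry of the product of the matrices $Dg$ at times $n+n_*,\dots,n+\ell-1$. Since $\gamma'$ is constant on each $U_a$, the number $\mathcal J$ depends only on the word. By (5.2), changing one letter changes $\mathcal J$ by a bounded factor.

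If all unprescribed letters are $0$, then $\log\mathcal J\le\ell\log\lambda+\epsilon\ell\log\Lambda$. If they are all $1$, then $\log\mathcal J\ge(\ell-n_*-\epsilon\ell)\log(\Lambda-1)$. For small $\epsilon$ and large $\ell_*$, the first bound is below $s\ell$ and the second is above it. Changing the letters one at a time, we find a word satisfying (b). ∎

### 5.2. The perturbation

List the dyadic rationals as $d_0,d_1,\dots$, allowing repetitions, so that $k2^{-a}$ (with $k\in\mathbb Z$, $a\ge0$) occurs with an index at most $C(1+|k|+a)^2$.

Fix a large integer $j_0$. A *message* is a triple of integers $\mu=(j,m,z)$ with $j\ge j_0$, $m\ge2$ and $0\le z<2^{m-1}$. With $P=2^j$, its *pattern* assigns:

* the word $\mathsf A0^{j-1}1$ to the times $0,\dots,j$;
* the binary digits of $z$, padded with leading zeros, to the times $P,2P,\dots,(m-1)P$;
* the letter $\#$ to the time $mP$.

The patterns of two distinct messages assign different letters to some common time.

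Let $\omega:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$\phi_\mu(x)=d_z\ \omega\big(|d_z|^{1/r_1}J^0_{mP}(x)\big)\prod_{(i,a)}\chi_a(\pi g^ix),\qquad\phi=\sum_\mu\phi_\mu,$$
where the product runs over the pairs (time, letter) in the pattern of $\mu$.

**Lemma 5.2.** *The series converges in $C^r$, and $\|\phi\|_{C^r}\to0$ as $j_0\to\infty$. Moreover, suppose that $\pi g^ix\in V_a$ for all $(i,a)$ in the pattern of $(j,m,z)$, and that*
$$|d_z|\,J^0_{mP}(x)^{r_1}\le1.\tag{5.5}$$
*Then $\phi(x)=d_z$.*

*Proof.* Suppose $\phi_\mu\not\equiv0$, and put $Y=|d_z|^{-1/r_1}$. On the support of $\phi_\mu$ we have $2^{mP}\le J^0_{mP}\le2Y$.

By (5.3), derivatives of order $k\ge1$ of the factor $\omega(J^0_{mP}/Y)$ are $O(Y^k)$ there. Those of $\chi_a\circ\pi g^i$ are $O(2^{i-mP}Y^k)$. The Leibniz rule gives $\|\phi_\mu\|_{C^k}\le C_kY^{k-r_1}$ for all integers $k\ge0$, uniformly in $\mu$. By interpolation,
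$$\|\phi_\mu\|_{C^r}\le CY^{r-r_1}\le C\,2^{-mP(r_1-r)}.$$
Therefore
$$\sum_\mu\|\phi_\mu\|_{C^r}\le C\sum_{j\ge j_0}\sum_{m\ge2}2^{m}\,2^{-m2^j(r_1-r)},$$
which is finite for large $j_0$ and tends to $0$.

In the last assertion, $\phi_\mu(x)=d_z$. Every other term vanishes at $x$, because its pattern conflicts with that of $\mu$. ∎

Define $f:X\times X\to X\times X$ by
$$f(x,y)=\big(g(x)+\chi_{\mathsf B}(\pi x)\,\phi(y)\,e,\ \ g(y)+\chi_{\mathsf B}(\pi y)\,\phi(x)\,e\big).\tag{5.6}$$
For large $j_0$, the map $f$ is $C^r$-close to $g\times g$. So it is expanding or Anosov, with $\kappa(f)<\kappa_0$, and it fixes $0$.

The two perturbation terms are supported where $(\pi x,\pi y)$ lies in $U_{\mathsf B}\times U_{\mathsf A}$ and in $U_{\mathsf A}\times U_{\mathsf B}$, respectively. These sets are disjoint, so $Df$ is block triangular at every point. When $b=1$, both diagonal blocks have determinant $1$, so $f$ preserves volume.

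## 6. Bob's strategy

Fix $\alpha\in(0,1)$. Choose $P=2^j$, with $j\ge j_0$ large in terms of $\alpha$, and define $\beta\le1/2$ by $\alpha\beta=e^{-SP}$. We show that in the $(\alpha,\beta)$-game on the flat torus $X\times X$, Bob can force the orbit of the outcome to accumulate at $0$.

Put $C_\dagger=4C_*$. For $k\ge1$, Bob's $k$th ball has centre $(x^k,y^k)$ and radius $R_k=(\zeta/C_\dagger)e^{-kSP}$.

For each factor, Bob keeps a sequence of kicks, initially zero. These record the perturbations that he intends the final orbit to undergo. We write $G_i,J_i$ for the first factor and $G_i',J_i'$ for the second, always using the current kicks.

He also keeps times $n_k\equiv0$ and $n_k'\equiv P/2\pmod P$, called *horizons*, such that
$$e^{-kSP}J_{n_k}(x^k),\quad e^{-kSP}J'_{n'_k}(y^k)\ \in\ [C_\dagger^{-1},C_\dagger].\tag{6.1}$$
Thus (5.4) applies throughout his ball, up to the horizon of each factor.

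Call a time a *gap* for the first factor if its residue modulo $P$ lies in $[0,P/8]$. Call it a gap for the second factor if the residue lies in $[P/2,5P/8]$. No time is a gap for both. Bob will write a letter at every time that is not a gap.

### 6.1. Moves

**The first ball.** Bob applies Lemma 5.1 at the point $0$, with $\ell=uP$ and no prescribed letters. He uses $n=0$ in the first factor and $n=P/2$ in the second, and he defines $s$ by $e^{s\ell}J^0_n(0)=e^{SP}$.

Since $0\le\log J_n^0(0)\le SP/(2v)$, we have $s\in[S/v,S/u]$. So (6.1) holds for $k=1$. By (5.4), the times $0,\dots,P/2$ in the second factor carry the letter $0$.

**Later balls.** We describe the first factor; the second is treated in the same way. Let $\bar x$ be the first component of Alice's centre. By (6.1) and (5.4), $J_{n_k}(\bar x)\asymp e^{kSP}$. So there is an integer $w=w(\alpha)$, independent of $P$, with
$$\zeta/J_{n_k+w}(\bar x)\le\alpha R_k/4.$$

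Bob chooses either a *fast* move, $n_{k+1}=n_k+uP$, or a *slow* move, $n_{k+1}=n_k+vP$. He applies Lemma 5.1 at $\bar x$ with
$$n=n_k+w,\qquad n+\ell=n_{k+1},\qquad e^{s\ell}J_n(\bar x)=e^{(k+1)SP}.$$
Here $s\ell=SP+O_\alpha(1)$, so $s\in\mathcal I$ for large $P$. Kicks will only ever be placed before the current horizon, so the lemma applies. It gives $x^{k+1}$ satisfying (6.1).

The new centre is within $\alpha R_k/2$ of Alice's centre, and the new radius is at most $\alpha R_k/2$. So the move is legal. For large $P$, the times skipped between $n_k$ and $n_k+w+n_*$ are gaps, and Bob may prescribe $j+v+2$ letters in each move.

### 6.2. Edits

An *edit* changes one kick and leaves Bob's ball unchanged. It rewrites the most recent part of the itinerary. We state the lemma for the first factor; it holds equally for the second.

**Lemma 6.1 (editing).** *Let the current round be $k$, let $k'<k$, and let $\tau<n_{k'}$. Suppose that the kicks of this factor vanish at all times $\ge\tau$ and have not changed since round $k'$. Prescribe letters at no more than $\epsilon(n_k-n_{k'})$ times in $[n_{k'}+n_*,n_k]$. Then there is $h=d_z$ such that setting $h_\tau=h$ has the following effects.*

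1. *For $i\le n_{k'}$, the point $G_ix^k$ moves by at most $10^{-3}2^{i-n_{k'}}$, and $J_i(x^k)$ changes by a bounded factor.*
2. *For $n_{k'}+n_*\le i\le n_k$, the new point $G_ix^k$ is within $10^{-3}2^{i-n_k}$ of the corresponding point of an orbit satisfying (a) and (c) of Lemma 5.1 for the prescribed letters.*
3. *Condition (6.1) still holds at round $k$.*

*Moreover $|h|\le CJ_\tau(x^k)e^{-k'SP}$, and $z$ has $O_P\big(k-k'+\log(n_k-\tau)\big)$ binary digits.*

*Proof.* Put $\xi=G_{\tau+1}x^k$, $n=n_{k'}-\tau-1$ and $\ell=n_k-n_{k'}$. By (5.2), (5.4) and (6.1),
$$J_{\tau+1}(x^k)\,J^0_n(\xi)\asymp e^{k'SP},\tag{6.2}$$
with constants independent of $P$. Define $s$ by
$$e^{s\ell}J_{\tau+1}(x^k)J_n^0(\xi)=e^{kSP}.$$
Then $s\ell=(k-k')SP+O(1)$ and $uP\le\ell/(k-k')\le vP$. So $s\in\mathcal I$ for large $P$.

Apply Lemma 5.1 at $\xi$ with zero kicks, and obtain $t$. Let $a$ be the least integer with $2^{-a}\le\zeta/J^0_{n+\ell}(\xi+te)$. Round $t$ towards zero to a multiple $h$ of $2^{-a}$.

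Assertion 1 follows from (5.2) and from (5.4) applied to $\xi$ and $\xi+he$. Assertion 2 follows from (5.4) applied to $\xi+te$ and $\xi+he$. For assertion 3, Lemma 5.1(b), (5.4) and (5.2) lose factors of at most $C_*$, $2$ and $2$, whose product is $C_\dagger$.

The bound on $h$ follows from $|h|\le\zeta/J^0_n(\xi)$ and (6.2). Finally, $2^a|h|\le2C_*e^{s\ell}$ and $a=O(n_k-\tau)$, which gives the bound on $z$. ∎

**Written letters persist.** Consider a time $i$ at which a letter has been written and has not since been overwritten by an edit. Suppose $i$ is not a gap. Each later move or edit displaces the time-$i$ position of the centre's orbit by at most $10^{-3}2^{i-n}$. Here $n\ge i$ is the horizon $n_k$ or $n_{k'}$ from which that operation starts.

In the strategy below, each $n$ is used at most twice in each factor. Including the rounding error, and the passage from the centre to any other point of the ball, the total displacement is at most $6\cdot10^{-3}$. Hence the following holds at every round, in each factor.

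> **(P)** If $|x-x^k|\le R_k$ and $i\le n_k$ is not a gap, then $\pi G_ix\in V_a$, where $a$ is the letter most recently written at time $i$.

### 6.3. One stage

Fix an integer $H\ge2$ with
$$Hv+u>r_1(Hu+v).\tag{6.3}$$
This is possible because $v>r_1u$.

Bob plays in consecutive stages. Each stage has a large integer parameter $l$, and these parameters tend to infinity. Put $L=l^5$. From now on, implied constants may depend on $P$ but not on the stage.

Suppose a stage starts at round $k_0$, with horizons $t_0$ and $t_0+P/2$, and with no nonzero kicks at times $\ge t_0$.

**Step 1: unequal expansion.** Each factor makes the moves in its row of the table, from left to right.

| | Phase I | Phase II | Phase III |
|---|---|---|---|
| first factor | $(H-1)Lv$ fast | $HLu$ slow | $Lv$ fast |
| second factor | $(H-1)Lu$ slow | $HLv$ fast | $Lu$ slow |

Each phase advances the two horizons by the same amount, though it takes different numbers of rounds in the two factors. Both rows end at round $K=k_0+HL(u+v)$, with horizons $T$ and $T+P/2$, where $T=t_0+2HLuvP$. Put
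$$\tau=t_0+(H-1)LuvP+3P/4,\qquad\sigma=\tau+HLuvP+1.$$

During these moves Bob prescribes the following letters. For large $P$, none of the times involved is a gap.

* In the first factor: the word $\mathsf A0^{j-1}1$ starting at time $\tau$, zeros at times $\tau+P,\tau+2P,\dots$, and $\mathsf B$ at time $\sigma$.
* In the second factor: $\mathsf B$ at time $\tau$, the word $\mathsf A0^{j-1}1$ starting at time $\sigma$, and zeros at times $\sigma+P,\sigma+2P,\dots$.

The times $\tau$ and $\sigma$ lie within $P$ of the ends of Phases I and II. So (6.1), (5.1) and (5.4) give, on Bob's $K$th ball and up to errors $O(1)$,
$$\begin{aligned}\log J_\tau&=\big(K-(Hu+v)L\big)SP,&\qquad\log J_\sigma&=(K-vL)SP,\\ \log J'_\tau&=\big(K-(Hv+u)L\big)SP,&\log J'_\sigma&=(K-uL)SP.\end{aligned}\tag{6.4}$$
By Lemma 6.1, these estimates remain valid on Bob's current ball after the edits below.

**Step 2: edit the second factor.** Bob applies Lemma 6.1 to the second factor, with kick time $\tau$ and $k'=K-l^2$. He prescribes zeros throughout $[T-2l,T]$ and at the times congruent to $\sigma$ modulo $P$. For large $P$ and $l$, this is a proportion less than $\epsilon$ of the rewritten interval, and that interval begins after $\sigma+j$.

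He obtains a kick $h'_\tau=d_z$, where $z$ has $O(l^2)$ binary digits and
$$\log|d_z|\le-(Hv+u)LSP+O(l^2).\tag{6.5}$$

**Step 3: encode that kick in the first factor.** Bob makes $l^3$ fast moves in both factors, reaching round $K_1=K+l^3$. In the second factor he continues to write zeros at the times congruent to $\sigma$.

In the first factor there are $ul^3$ new times congruent to $\tau$. At these he writes the digits of $z$, padded with leading zeros, followed by $\#$ at the last such time, $\tau+mP$.

The first factor has no nonzero kicks at times $\ge\tau$ yet. So by (P), whenever $|x-x^{K_1}|\le R_{K_1}$, the $g$-orbit of $G_\tau x$ shows the pattern of $(j,m,z)$. By (5.2), (6.1) and (6.4),
$$\log J^0_{mP}(G_\tau x)\le(Hu+v)LSP+O(l^3).$$
With (6.3) and (6.5), this gives (5.5) for large $l$. By Lemma 5.2,
$$\phi(G_\tau x)=h'_\tau\qquad\text{whenever }|x-x^{K_1}|\le R_{K_1}.\tag{6.6}$$
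No later edit changes the map $G_\tau$, so (6.6) remains true.

**Step 4: edit the first factor.** Bob applies Lemma 6.1 to the first factor, with kick time $\sigma$, $k=K_1$ and $k'=K-l^2$. He prescribes zeros throughout $[T-2l,T]$.

He obtains a kick $h_\sigma=d_{z'}$, where $z'$ has $O(l^3)$ binary digits and
$$\log|d_{z'}|\le-vLSP+O(l^2).$$

**Step 5: encode that kick in the second factor.** Bob makes $l^4$ fast moves in both factors, reaching round $K_2=K_1+l^4$. As in Step 3, he completes a message $(j,m',z')$, this time in the second factor at the times congruent to $\sigma$.

The second factor has no nonzero kicks at times $\ge\sigma$. For $|y-y^{K_2}|\le R_{K_2}$,
$$\log J^0_{m'P}(G'_\sigma y)\le uLSP+O(l^4).$$
Since $v>r_1u$, condition (5.5) again holds for large $l$. Hence
$$\phi(G'_\sigma y)=h_\sigma\qquad\text{whenever }|y-y^{K_2}|\le R_{K_2}.\tag{6.7}$$
No later edit changes $G'_\sigma$.

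The horizons again differ by $P/2$, and all nonzero kicks precede them. So the next stage can begin.

### 6.4. The outcome

Let $(x,y)$ be the point of intersection. The kicks and letters up to any given time eventually stop changing, and we now use their final values. We claim that
$$f^i(x,y)=(G_ix,\,G'_iy)\qquad\text{for all }i\ge0.\tag{6.8}$$
We argue by induction on $i$, using (P) and (5.6).

* Suppose $i$ is the time $\tau$ of some stage. The two letters are $(\mathsf A,\mathsf B)$. So the first perturbation term vanishes, and the second equals $h'_\tau e$ by (6.6).
* Suppose $i$ is the time $\sigma$ of some stage. The two letters are $(\mathsf B,\mathsf A)$. So the second term vanishes, and the first equals $h_\sigma e$ by (6.7).
* At any other time, both kicks are zero. At least one factor is not in a gap, and its letter is $0$, $1$ or $\#$. So both perturbation terms vanish.

This proves (6.8).

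In each stage, the two edits write zeros throughout $[T-2l,T]$. By Lemma 5.1(c) and Lemma 6.1(2), just after its edit each factor has first coordinate $O(2^{-l})$ at times $T-l-1$ and $T-l$. When $b=1$, the first of these is the second coordinate at time $T-l$.

Every subsequent move or edit in that factor starts from a horizon at least $T$. Together they displace these positions by $O(2^{-l})$. Therefore
$$d\big(f^{T-l}(x,y),\,0\big)=O(2^{-l}).$$
Since $l\to\infty$, the outcome does not belong to $E(f,0)$. So $E(f,0)$ is not $\alpha$-winning. As $\alpha$ was arbitrary, Theorem B is proved. ∎

## References

[AGK] J. An, L. Guan, D. Kleinbock, *Nondense orbits on homogeneous spaces and applications to geometry and number theory*, arXiv:2001.05174.

[BFK] R. Broderick, L. Fishman, D. Kleinbock, *Schmidt's game, fractals, and orbits of toral endomorphisms*, Ergodic Theory Dynam. Systems 31 (2011), 1095–1107.

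[BFKRW] R. Broderick, L. Fishman, D. Kleinbock, A. Reich, B. Weiss, *The set of badly approximable vectors is strongly $C^1$ incompressible*, Math. Proc. Cambridge Philos. Soc. 153 (2012), 319–339.

[BFS] R. Broderick, L. Fishman, D. Simmons, *Badly approximable systems of affine forms and incompressibility on fractals*, J. Number Theory 133 (2013).

[Da] S. G. Dani, *On orbits of endomorphisms of tori and the Schmidt game*, Ergodic Theory Dynam. Systems 8 (1988), 523–529.

[Du] J. Duvall, *Absolute winning exceptional sets for intermittent interval maps*, arXiv:2607.07947.

[FKMS] L. Fishman, D. Kleinbock, K. Merrill, D. Simmons, *Intrinsic Diophantine approximation on manifolds: general theory*, arXiv:1509.05439.

[J] H. Ji, *Absolute winning properties of exceptional sets for rational maps*, arXiv:2610.27796.

[KW] D. Kleinbock, B. Weiss, *Values of binary quadratic forms at integer points and Schmidt games*, Contemp. Math. 631 (2015).

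[S] W. M. Schmidt, *On badly approximable numbers and certain games*, Trans. Amer. Math. Soc. 123 (1966), 178–199.

[T1] J. Tseng, *Schmidt games and Markov partitions*, Nonlinearity 22 (2009), 525–543; arXiv:0807.2184.

[T2] J. Tseng, *Nondense orbits for Anosov diffeomorphisms of the 2-torus*, arXiv:1503.02273.

[U] M. Urbański, *The Hausdorff dimension of the set of points with nondense orbit under a hyperbolic dynamical system*, Nonlinearity 4 (1991), 385–397.

[W1] W. Wu, *Schmidt games and nondense forward orbits of certain partially hyperbolic systems*, arXiv:1311.5309.

[W2] W. Wu, *Modified Schmidt games and non-dense forward orbits of partially hyperbolic systems*, arXiv:1504.01835.

[W3] W. Wu, *On non-dense orbits of certain non-algebraic dynamical systems*, arXiv:1507.08149.

[Y] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987), 285–300.
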